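\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{main}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{problem}{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\sub}{\subseteq}
\newcommand{\floor}[1]{\lfloor{#1}\rfloor}
\newcommand{\ceil}[1]{\lceil{#1}\rceil}
\newcommand{\pD}[1]{{}^{p}\!D^{\ge #1}}
\renewcommand{\det}{\mathrm{det}}
\DeclareMathOperator{\prk}{prk}
\DeclareMathOperator{\ark}{ark}
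\DeclareMathOperator{\grk}{grk}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\GL}{GL}

\title{The exact partition rank of the determinant,\\ and a bound on its strength}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the shortest ways to write the $n\times n$ determinant $\det_n$ as a sum of products. Over an arbitrary field, we:
\begin{itemize}
\item Compute the partition rank of $\det_n$ for every $n$: it is $n$ if $n$ is odd or $n=2$, and $n-1$ if $n\ge4$ is even. Lampert and Moshkovitz had proved a logarithmic lower bound, which Chen and Zhao raised to the largest prime not exceeding $n$.
\item Classify the expansions that are shorter than Laplace's: each one is a row expansion of the Pfaffian of the Gram matrix of the rows, with respect to some symplectic form.
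\item Prove that the strength of $\det_n$ (where the factors need not be multilinear) exceeds $\sqrt n$ for every $n\ge 2$. The best exponent previously proved for all large $n$ was $0.475$.
\end{itemize}
The partition rank bound comes from the hard Lefschetz theorem for Grassmannians, and the strength bound from Artin vanishing for perverse sheaves.
\end{abstract}

\section{Introduction}

How many products must be added to obtain a determinant? For the $n\times n$ determinant $\det_n$, expanding along a row shows that $n$ are enough. Lampert and Moshkovitz~\cite{LM} proved that $n$ are needed if every product has a linear factor, and asked what happens when this restriction is relaxed.

Regard $\det_n$ as a multilinear form in the rows $v_1,\ldots,v_n\in\F^n$. Its \emph{partition rank}~\cite{Naslund}, written $\prk(\det_n)$, is the least $r$ for which
\begin{equation}\label{eq:dec}
\det_n=\sum_{i=1}^r Q_iR_i,
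\end{equation}
where $Q_i$ is multilinear in the rows indexed by a nonempty set $I_i\subsetneq[n]$, and $R_i$ is multilinear in the other rows. It is shown in~\cite{LM} that $\prk(\det_n)\ge\log_2(n)+1$ and that $\prk(\det_4)=3$. Chen and Zhao~\cite{CZ} then proved $\prk(\det_n)\ge p(n)$, where $p(n)$ is the largest prime not exceeding $n$. This settles the case of prime $n$, and gives $n-n^{0.525}\le\prk(\det_n)\le n$ for large $n$. Our first result closes the remaining gap.

\begin{main}[see Theorems~\ref{thm:LB} and~\ref{thm:UB}]\label{main:exact}
Over any field, and for every $n\ge2$,
\[
\prk(\det_n)=\begin{cases} n & \text{if $n$ is odd or $n=2$,}\\ n-1 & \text{if $n\ge4$ is even.}\end{cases}
\]
\end{main}

The upper bound for even $n$ is a classical identity, which writes the determinant as a Pfaffian. The three-term formula for $\det_4$ in~\cite{LM} is its first instance. We show that there is no other way to save a summand.

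\begin{main}[see Theorem~\ref{thm:unique}]
For even $n\ge4$, every partition rank decomposition of $\det_n$ with $n-1$ summands is a Pfaffian expansion.
\end{main}

If factors of small degree are forbidden, the same method gives lower bounds that are as large as quadratic in $n$.

\begin{main}[see Theorem~\ref{thm:balanced}]
If all the factors in~\eqref{eq:dec} have degree at least $k$, then $r\ge k(n-k)/2+1$.
\end{main}

The \emph{strength} $\str(\det_n)$ is defined like the partition rank, except that the factors may be arbitrary forms of positive degree. Lampert and Moshkovitz conjectured that it tends to infinity. Chen and Zhao~\cite{CZ} confirmed this by proving
\begin{equation}\label{eq:CZ}
\str(\det_n)\ge \frac{p(n)}{n-p(n)+1}\ge(1-o(1))\,n^{0.475}.
\end{equation}
The first bound in~\eqref{eq:CZ} is sharp for prime $n$, and is strong whenever $n$ closely follows a prime. Its worst case, however, is governed by the largest gaps between primes, and even the Riemann hypothesis is only known to give $\Omega(\sqrt n/\log n)$ by this route. We prove a bound that does not involve primes.

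\begin{main}[see Theorem~\ref{thm:strength}]\label{main:strength}
Over any field, and for every $n\ge2$, $\str(\det_n)>\sqrt n$.
\end{main}

In the other direction, Theorem~\ref{main:exact} gives $\str(\det_n)\le n-1$ for all even $n\ge4$. This rules out the possibility, raised in~\cite{LM}, that $\str(\det_n)=n$ whenever $n\ne4$. We have not been able to determine the strength, or to prove a linear lower bound for all $n$ (see Remark~\ref{rem:limit}).

\begin{problem}
Is $\str(\det_n)=\prk(\det_n)$ for every $n$?
\end{problem}

\subsection{Structure versus randomness}

One reason for interest in $\prk(\det_n)$ is its comparison with the analytic rank $\ark$~\cite{GW} and the geometric rank $\grk$~\cite{KMZ}. Following~\cite{LM}, let $A(d)$ and $G(d)$ be the suprema of $\prk(T)/\ceil{\ark(T)}$ and of $\prk(T)/\grk(T)$ over nonzero $d$-linear forms $T$. Chen and Ye~\cite{CY} recently proved that partition rank and analytic rank over finite fields agree up to a factor depending only on $d$. As for the size of that factor, $\ceil{\ark(\det_d)}=2$ over every finite field and $\grk(\det_d)=2$ over every field~\cite{LM}. Theorem~\ref{main:exact} therefore gives the exact separation that the determinant provides:
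\[
A(d),\,G(d)\ \ge\ \ceil{d/2}-\tfrac12\qquad\text{for every } d\ge2.
\]
The corresponding bound in~\cite{CZ} is $p(d)/2$.

\subsection{Methods}

The idea of obstructing a short decomposition by a top Chern class is due to Chen and Zhao~\cite{CZ}. They work on $\mathrm{PGL}_n$, where the relevant class is torsion, and this is how primes enter their bounds. We instead rescale each row separately. The obstruction then lies in the rational cohomology of the flag variety, where the hard Lefschetz theorem is available. (For combinatorial uses of that theorem on flag varieties, see Stanley~\cite{Stanley}.)

The proof of Theorem~\ref{main:strength} is independent of this. It is in the spirit of Bruns and Schw\"anzl~\cite{BS}, who used \'etale cohomology to show that $2n$ equations are needed to define the matrices of rank at most $n-2$. We need a bound for an unknown \emph{subvariety} of that locus, which we obtain by an induction along the rank stratification.

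Throughout, $\ell$ is a prime different from the characteristic of $\F$, and we suppress Tate twists in $\ell$-adic cohomology.

\section{Partition rank of the determinant}

We first prove the lower bounds, then give the matching expansion, and finally show that it is unique. By exchanging $Q_i$ and $R_i$ if necessary, we may assume in~\eqref{eq:dec} that $|I_i|\le n/2$ for all $i$.

\subsection{Partition rank lower bound}

Let $\sigma_1,\ldots,\sigma_n$ be the elementary symmetric polynomials in $x_1,\ldots,x_n$, and let
\[
C_n=\Q[x_1,\ldots,x_n]/(\sigma_1,\ldots,\sigma_n)
\]
be the coinvariant algebra, graded by degree. For $I\sub[n]$ put $x_I=\sum_{j\in I}x_j$.

Let $\Fl_n$ be the variety of flags $0=E_0\subset E_1\subset\cdots\subset E_n$ in $n$-dimensional space. Borel's presentation~\cite{Borel} identifies $C_n$ with the rational cohomology ring of $\Fl_n(\mathbb C)$, with $x_j=c_1((E_j/E_{j-1})^*)$. This presentation follows from the projective bundle formula, so it also gives $H^*(\Fl_n,\Ql)=C_n\otimes\Ql$ over any algebraically closed field.

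\begin{lemma}\label{lem:chern}
For any decomposition~\eqref{eq:dec}, over any field, $x_{I_1}\cdots x_{I_r}=0$ in $C_n$.
\end{lemma}

\begin{proof}
We may assume that $\F$ is algebraically closed. Let $Y\subset(\PP^{n-1})^n$ be the open set of $n$-tuples of linearly independent lines $(L_1,\ldots,L_n)$, and write $L_j$ also for the $j$-th tautological line bundle on $Y$. Define $\pi\colon Y\to\Fl_n$ by $E_j=L_1+\cdots+L_j$. A point in the fiber over a given flag is a choice, for each $j$, of a complement to $E_{j-1}$ in $E_j$. Thus $\pi$ is a Zariski locally trivial bundle of affine spaces, and $\pi^*$ is an isomorphism on $\ell$-adic cohomology. As $L_j\cong\pi^*(E_j/E_{j-1})$, we get $H^*(Y,\Ql)=C_n\otimes\Ql$ with $x_j=c_1(L_j^*)$.

The form $Q_i$ is a section of $\bigotimes_{j\in I_i}L_j^*$, whose first Chern class is $x_{I_i}$. By~\eqref{eq:dec}, the sections $Q_1,\ldots,Q_r$ have no common zero on $Y$. The direct sum of these $r$ line bundles therefore has a nowhere vanishing section, so its top Chern class $x_{I_1}\cdots x_{I_r}$ is zero in $C_n\otimes\Ql$, and hence in $C_n$.
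\end{proof}

The next lemma says that a large set $I$ is of no help in making a short product vanish.

\begin{lemma}\label{lem:HL}
Let $I\subset[n]$ have size $k$, where $0<k<n$. If $2j<k(n-k)$, then multiplication by $x_I$ is injective on the degree $j$ part of $C_n$.
\end{lemma}

\begin{proof}
By symmetry we may take $I=[k]$. Let $B=\bigoplus_i B_i$, where $B_i$ is the rational cohomology in degree $2i$ of the Grassmannian of $k$-planes in $\mathbb C^n$. This is a smooth projective variety of dimension $D=k(n-k)$. The map from $\Fl_n(\mathbb C)$ that sends a flag to $E_k$ is a tower of projective bundles. Hence $C_n$ is a free $B$-module, with a basis $(b_\alpha)$ of homogeneous elements of nonnegative degree.

The element $x_{[k]}=c_1(\bigwedge^k E_k^*)$ lies in $B_1$ and is the hyperplane class of the Pl\"ucker embedding. By the hard Lefschetz theorem, multiplication by $x_{[k]}^{D-2i}$ is a bijection $B_i\to B_{D-i}$ for $2i\le D$. So $x_{[k]}$ acts injectively on $B_i$ when $2i<D$. An element of $C_n$ of degree $j$ has the form $\sum_\alpha g_\alpha b_\alpha$ with each $g_\alpha\in B$ homogeneous of degree at most $j$, and the lemma follows.
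\end{proof}

We can now describe the vanishing products with fewer than $n$ factors.

\begin{proposition}\label{prop:products}
Let $r\le n-1$, and let $I_1,\ldots,I_r\subset[n]$ satisfy $1\le|I_i|\le n/2$. Suppose that $x_{I_1}\cdots x_{I_r}=0$ in $C_n$. Then $n\ge4$ is even, $r=n-1$, and the $I_i$ are distinct, pairwise intersecting sets of size $2$.
\end{proposition}

\begin{proof}
Choose $J\sub[r]$ minimal such that the polynomial $P=\prod_{i\in J}x_{I_i}$ is zero in $C_n$. Suppose that $k=|I_i|\ge3$ for some $i\in J$. Then $n\ge6$ and
\[
k(n-k)\ge3(n-3)>2(n-2)\ge2(|J|-1).
\]
By Lemma~\ref{lem:HL} the factor $x_{I_i}$ can be cancelled, contradicting minimality. Hence $|I_i|\le2$ for all $i\in J$.

Since $P$ is homogeneous of degree less than $n$, it lies in the ideal $(\sigma_1,\ldots,\sigma_{n-1})$. Therefore $P$ vanishes at every ordering $(\zeta_1,\ldots,\zeta_n)$ of the complex roots of $t^n-1$. A factor $x_a$ is nonzero at such a point, and a factor $x_a+x_b$ vanishes only if $\zeta_a=-\zeta_b$. It follows that $n$ is even, and that some $I_i$ has size $2$, so $n\ge4$.

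Every perfect matching $\mathcal M$ of $[n]$ is the set of pairs $\{a,b\}$ with $\zeta_a=-\zeta_b$ for some ordering. Thus
\[
\nu(\mathcal M):=|\{i\in J: I_i\in\mathcal M\}|\ge1\qquad\text{for every }\mathcal M.
\]
A uniformly random perfect matching contains a given pair with probability $1/(n-1)$, so the average of $\nu$ is
\[
\frac{|\{i\in J:|I_i|=2\}|}{n-1}\le\frac r{n-1}\le1.
\]
Equality must hold throughout. That is, $r=n-1$, $J=[r]$, every $I_i$ has size $2$, and $\nu$ is identically $1$. Two pairs that are equal or disjoint belong to a common perfect matching, so the $I_i$ are distinct and pairwise intersecting.
\end{proof}

Lemma~\ref{lem:chern} and Proposition~\ref{prop:products} together give the lower bound in Theorem~\ref{main:exact}.

\begin{theorem}\label{thm:LB}
For every $n\ge2$ we have $\prk(\det_n)\ge n-1$. If $n$ is odd or $n=2$, then $\prk(\det_n)\ge n$.\qed
\end{theorem}

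When all the factors have large degree, Lemma~\ref{lem:HL} alone gives much more.

\begin{theorem}\label{thm:balanced}
Let $1\le k\le n/2$. If $k\le|I_i|\le n-k$ for every $i$ in~\eqref{eq:dec}, then $r\ge k(n-k)/2+1$.
\end{theorem}

\begin{proof}
Otherwise $2(r-1)<k(n-k)\le|I_i|(n-|I_i|)$ for all $i$. By Lemma~\ref{lem:HL}, each $x_{I_i}$ then acts injectively in all degrees up to $r-1$. Multiplying $1\in C_n$ by the $x_{I_i}$ one at a time gives $x_{I_1}\cdots x_{I_r}\neq0$, contrary to Lemma~\ref{lem:chern}.
\end{proof}

\subsection{Partition rank upper bound}

The Laplace expansion gives $\prk(\det_n)\le n$ for all $n\ge 2$. For even $n$ we use two classical properties of the Pfaffian (see~\cite{Knuth} for background and history). Both are polynomial identities over $\mathbb Z$: for an alternating $n\times n$ matrix $\Omega=(\Omega_{ij})$ and any $n\times n$ matrix $X$,
\[
\Pf(X\Omega X^t)=\det(X)\Pf(\Omega),\qquad
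\Pf(\Omega)=\sum_{b=2}^n(-1)^b\,\Omega_{1b}\Pf\big((\Omega_{ij})_{i,j\notin\{1,b\}}\big).
\]

\begin{theorem}\label{thm:UB}
Let $n\ge4$ be even, and let $\omega$ be a nondegenerate alternating form on $\F^n$ with matrix $\Omega$. Then
\begin{equation}\label{eq:pf}
\det_n(v_1,\ldots,v_n)=\frac1{\Pf(\Omega)}\sum_{b=2}^n(-1)^b\,\omega(v_1,v_b)\,\Pf\big((\omega(v_i,v_j))_{i,j\notin\{1,b\}}\big).
\end{equation}
In particular, $\prk(\det_n)\le n-1$.
\end{theorem}

\begin{proof}
If $X$ has rows $v_1,\ldots,v_n$, then $X\Omega X^t=(\omega(v_i,v_j))_{i,j}$. Expanding its Pfaffian along the first row gives~\eqref{eq:pf}. The Pfaffian in the $b$-th summand is multilinear in the $n-2>0$ rows other than $v_1$ and $v_b$. Nondegenerate alternating forms exist on $\F^n$ for every field $\F$, since $n$ is even.
\end{proof}

This completes the proof of Theorem~\ref{main:exact}. The formula for $\det_4$ in~\cite{LM} is the case of~\eqref{eq:pf} in which $\Omega_{ij}=1$ for all $i<j$.

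\subsection{Uniqueness of the short expansion}

By a \emph{Pfaffian expansion} of $\det_n$ we mean~\eqref{eq:pf} for some $\omega$, or an expansion obtained from it by permuting the rows and multiplying by the sign of the permutation.

We will use Rado's theorem~\cite{Rado} in the following form. Given subspaces $U_1,\ldots,U_m$ of a vector space, one can choose linearly independent vectors $u_b\in U_b$ if and only if $\dim\sum_{b\in J}U_b\ge|J|$ for every $J\sub[m]$.

\begin{theorem}\label{thm:unique}
Let $n\ge4$ be even. In any decomposition~\eqref{eq:dec} with $r=n-1$, the summands $Q_iR_i$ are, up to order, those of a Pfaffian expansion.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:chern} and Proposition~\ref{prop:products}, the $I_i$ are $n-1$ distinct, pairwise intersecting pairs. So either they have a common element, or $n=4$ and they form a triangle. In the second case, replacing one pair by its complement puts us in the first. After permuting the rows, we may therefore write
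\[
\det_n=\sum_{b=2}^nQ_b(v_1,v_b)R_b,
\]
where $Q_b$ is bilinear and $R_b$ does not involve $v_1$ or $v_b$.

Fix $0\ne v\in\F^n$. Let $H_b=\ker Q_b(v,\cdot)$, and let $U_b$ be its image in the $(n-1)$-dimensional space $\F^n/\F v$. Then $\dim U_b\ge n-2$, with equality exactly when $H_b$ is a hyperplane containing $v$. If $v_b\in H_b$ for all $b$, then $\det_n(v,v_2,\ldots,v_n)=0$. Hence one cannot choose linearly independent vectors from $U_2,\ldots,U_n$. By Rado's theorem, there is a nonempty $J\sub\{2,\ldots,n\}$ with
\[
n-2\le\dim\sum_{b\in J}U_b<|J|\le n-1.
\]
This forces $J=\{2,\ldots,n\}$, and forces all the $U_b$ to be the same subspace of dimension $n-2$. Thus all the $H_b$ are the same hyperplane, and it contains $v$.

Since $v$ was arbitrary, $\omega:=Q_2$ is alternating and nondegenerate, and $Q_b(v,\cdot)$ is a multiple of $\omega(v,\cdot)$ for every $v$. Write $Q_b(v,w)=\omega(T_bv,w)$. Every nonzero vector is an eigenvector of $T_b$, so $T_b$ is a scalar. Absorbing this scalar into $R_b$, we may assume that $Q_b=\omega$ for all $b$.

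Subtracting~\eqref{eq:pf} now gives an identity $\sum_{b=2}^n\omega(v_1,v_b)D_b=0$, where the polynomials $D_b$ do not involve $v_1$. As $\omega$ is nondegenerate, $\sum_{b=2}^nD_bv_b=0$. But the vectors of indeterminates $v_2,\ldots,v_n$ are linearly independent over the field of rational functions in their entries. So every $D_b$ is zero.
\end{proof}

\section{Strength of the determinant}

In this section we prove Theorem~\ref{main:strength}, in a form that does not even require the factors to be homogeneous.

\begin{theorem}\label{thm:strength}
Let $n\ge2$, and suppose that $\det_n=\sum_{i=1}^rf_ig_i$, where the $f_i$ and $g_i$ are polynomials with zero constant term over any field. Then $r(r-1)\ge n-1$. In particular, $r>\sqrt n$.
\end{theorem}

From now on $\F$ is algebraically closed, which is no loss of generality. Write $M_n$ for the affine space of $n\times n$ matrices, and put
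\[
\mu(t)=1+\floor{(t-1)^2/4}.
\]
We will deduce Theorem~\ref{thm:strength} from the following geometric statement.

\begin{proposition}\label{prop:zeros}
Let $n\ge2$, and let $V\subset M_n$ be the common zero set of $s$ polynomials. If $V$ contains the zero matrix but no matrix of rank $n-1$, then $n\le\mu(s)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:strength}]
Let $V$ be the common zero set of all the $f_i$ and $g_i$, so $0\in V$. By the product rule, the partial derivatives of $\det_n$ vanish on $V$. These are the $(n-1)\times(n-1)$ minors up to sign, so $V$ contains no matrix of rank $n-1$. Proposition~\ref{prop:zeros} gives $n\le\mu(2r)=1+r(r-1)$. Hence $r\ge2$, and $r^2\ge n-1+r>n$.
\end{proof}

\subsection{A complex on the space of matrices}

Let $S_k(m)\subset M_m$ be the set of matrices of corank exactly $k$. Its closure $Z_k(m)$, the set of matrices of corank at least $k$, is an irreducible normal variety of codimension $k^2$~\cite{BV}.

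These strata have a local product structure. After a change of bases, a given matrix of corank $k$ has block form $\left(\begin{smallmatrix}P&B\\C&D\end{smallmatrix}\right)$ with $P$ invertible of size $m-k$. The coordinates $\big(D-CP^{-1}B,\,(P,B,C)\big)$ then identify a Zariski neighborhood of it with
\begin{equation}\label{eq:schur}
M_k\times U_0,\qquad U_0\text{ open in }\A^{m^2-k^2},
\end{equation}
in such a way that the corank of a point is the corank of its first coordinate.

We work in the bounded derived category of constructible $\Ql$-sheaves, with the middle perverse $t$-structure. We write $H^i_y(N)$ for the cohomology of a complex $N$ with support in a closed point $y$. We use the following standard facts, of which the first three are in~\cite[\S\S2.2, 4.1, 4.2]{BBD}.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} If $N\in\pD a$, then $H^i_y(N)=0$ for all $i<a$ and all $y$. Conversely, suppose that for each stratum $\iota\colon S\hookrightarrow Y$ of a stratification of $Y$ by smooth varieties, the cohomology sheaves of $\iota^!N$ are locally constant and vanish in degrees below $a-\dim S$. Then $N\in\pD a$.
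\item\label{P2} Pullback along a smooth morphism of relative dimension $e$ maps $\pD a$ into $\pD{a+e}$.
\item\label{P3} Restriction to the zero set of one regular function maps $\pD a$ into $\pD{a-1}$. This is a consequence of Artin vanishing.
\item\label{P4} If a complex $N$ on an affine space $Y$ is equivariant under scaling, then $H^i_0(N)\cong H^i_c(Y,N)$. This is the contraction lemma~\cite{Springer,Braden}.
\end{enumerate}

For $m\ge1$, let $j\colon S_1(m)\hookrightarrow M_m$ be the inclusion, and define
\[
K_m=j_!\Ql[m^2-1].
\]
This complex restricts to zero on any variety that contains no matrix of corank $1$. The next lemma shows that it reaches lower and lower perverse degrees as the corank increases.

\begin{lemma}\label{lem:K}
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $H^i_0(K_m)$ is zero for $i<-2(m-1)$ and nonzero for $i=-2(m-1)$.
\item For $1\le k\le m$, the restriction of $K_m$ to the open set of matrices of corank at most $k$ lies in $\pD{-2(k-1)}$.
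\end{enumerate}
\end{lemma}

\begin{proof}
By~\ref{P4}, $H^i_0(K_m)=H_c^{i+m^2-1}(S_1(m),\Ql)$. Sending a matrix to its kernel and its image makes $S_1(m)$ a Zariski locally trivial bundle over $\PP^{m-1}\times\PP^{m-1}$ with fiber $\GL_{m-1}$. The cohomology of $\GL_{m-1}$ is an exterior algebra on generators of degrees $1,3,\ldots,2m-3$. By Poincar\'e duality, $H^b_c(\GL_{m-1},\Ql)$ vanishes for $b<(m-1)^2$ and is one-dimensional for $b=(m-1)^2$. The base is proper and simply connected, so the Leray spectral sequence gives the same conclusion for $H^b_c(S_1(m),\Ql)$. As $(m-1)^2-(m^2-1)=-2(m-1)$, this proves (a).

For (b), note that $K_m$ vanishes on the open stratum $S_0(m)$. Let $1\le c\le k$, and let $\iota$ be the inclusion of $S_c(m)$. In the chart~\eqref{eq:schur} around a point of $S_c(m)$, the complex $K_m$ is the pullback of $K_c[m^2-c^2]$ from $M_c$. By (a), the cohomology sheaves of $\iota^!K_m$ are therefore locally constant and vanish in degrees below $-2(c-1)-\dim S_c(m)$. Now apply~\ref{P1}.
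\end{proof}

We also need the usual transfer argument.

\begin{lemma}\label{lem:transfer}
Let $q\colon T\to Z$ be a finite surjective morphism of integral varieties, with $Z$ normal. For every complex $L$ on $Z$, the natural map $L\to q_*q^*L$ has a left inverse.
\end{lemma}

\begin{proof}
By the projection formula it is enough to treat $L=\Ql$. We may replace $T$ by any finite cover of it, so assume that $T$ is the normalization of $Z$ in a finite normal extension of its function field. The automorphism group $\Gamma$ of this extension acts transitively on each fiber of $q$. Thus $\Ql=(q_*\Ql)^\Gamma$, and averaging over $\Gamma$ is a left inverse.
\end{proof}

\subsection{Strength lower bound}

The following lemma is the main step. Roughly speaking, if $V$ avoids corank $1$ and contains a branched cover of all the matrices of rank at most $c$, then $V$ needs at least $2c+3$ equations, in addition to those that cut out the cover.

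\begin{lemma}\label{lem:key}
Let $2\le k\le m$, and let $U$ be open in $\A^e$. Let $V\sub M_m\times U$ be the common zero set of $s$ regular functions, with projection $p\colon V\to M_m$. Suppose that:
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $p^{-1}(S_1(m))$ is empty;
\item $y$ is an isolated point of $p^{-1}(0)$;
\item the dimension of $p^{-1}(Z_k(m))$ at $y$ is at least $\dim Z_k(m)$.
\end{enumerate}
Then $s-e\ge2(m-k)+3$.
\end{lemma}

\begin{proof}
Put $Z=Z_k(m)$, $a=-2(k-2)$ and $d=-2(m-1)$, so that $d<a$. Perverse truncation gives a distinguished triangle
\[
L\longrightarrow K_m\longrightarrow N\xrightarrow{\ +1\ },\qquad L={}^p\tau_{<a}K_m,\quad N={}^p\tau_{\ge a}K_m.
\]
Truncation commutes with restriction to open sets. So Lemma~\ref{lem:K}(b), applied to corank at most $k-1$, shows that $L$ is supported on $Z$. By~\ref{P1} we have $H^i_0(N)=0$ for $i<a$, and therefore $H^d_0(L)\cong H^d_0(K_m)\ne0$ by Lemma~\ref{lem:K}(a).

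By (i), $p^*K_m=0$, so $p^*L\cong p^*N[-1]$. Applying~\ref{P2} once and~\ref{P3} $s$ times gives $p^*N\in\pD{a+e-s}$. Hence, by~\ref{P1},
\begin{equation}\label{eq:vanish}
H^i_y(p^*L)=0\qquad\text{for all } i\le a+e-s.
\end{equation}

We claim that $H^d_y(p^*L)\ne0$. By (iii), $p^{-1}(Z)$ has an irreducible component $T$ through $y$ with $\dim T\ge\dim Z$. By (ii), the map $T\to Z$ is quasi-finite at $y$, so it becomes finite \'etale locally~\cite[18.12.1]{EGA}. That is, there are a connected \'etale neighborhood $(Z',0')$ of $(Z,0)$ and an open subscheme $T'$ of $T\times_ZZ'$ that is finite over $Z'$ and has $y'=(y,0')$ as its only point over $0'$. The variety $Z'$ is normal and connected, hence integral. Replace $T'$ by an irreducible component through $y'$. Its dimension is $\dim T\ge\dim Z'$, so the finite map $q\colon T'\to Z'$ is surjective.

Let $L'$ be the pullback of $L$ to $Z'$. Since $y$ and $y'$ are isolated in their fibers, pullback along $T'\to V\to M_m$ gives maps
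\[
H^d_0(L)\longrightarrow H^d_y(p^*L)\longrightarrow H^d_{y'}(q^*L').
\]
Since $L$ is supported on $Z$ and $Z'\to Z$ is \'etale, the first group is $H^d_{0'}(L')$. The last group is $H^d_{0'}(q_*q^*L')$, and the composite is induced by $L'\to q_*q^*L'$. It is injective by Lemma~\ref{lem:transfer}, which proves the claim.

Comparing the claim with~\eqref{eq:vanish} gives $d\ge a+e-s+1$, that is, $s-e\ge2(m-k)+3$.
\end{proof}

To finish, we start at the zero matrix and move to strata of smaller corank. Lemma~\ref{lem:key} forces the codimension of $V$ in the stratum to increase at regular intervals, and this can happen at most $s$ times.

\begin{proof}[Proof of Proposition~\ref{prop:zeros}]
Abbreviate $S_c=S_c(n)$ and $Z_c=Z_c(n)$. For integers $t\ge2$ we have
\begin{equation}\label{eq:mu}
\mu(t)=\mu(t-1)+\floor{(t-1)/2}\qquad\text{and}\qquad\mu(t)\ge t-1.
\end{equation}
We prove the following statement by strong induction on $m$.
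\begin{quote}
\emph{If $2\le m\le n$ and $V\cap S_m$ has an irreducible component $W$ of codimension $e$ in $S_m$, then $s-e\ge3$ and $m\le\mu(s-e)$.}
\end{quote}
The proposition is the case $m=n$, $W=\{0\}$, $e=0$.

Put $t=s-e$. Choose a smooth point $y$ of $W$ that lies on no other component of $V\cap S_m$. Use~\eqref{eq:schur} to identify a neighborhood of $y$ with $M_m\times U_0$. For $1\le c\le m$, the projection to $M_m$ maps $V\cap Z_c$ into $Z_c(m)$, and its fiber over $0$ coincides with $W$ near $y$. Therefore
\begin{equation}\label{eq:dim}
\dim_y(V\cap Z_c)\le\dim Z_c(m)+\dim W=\dim Z_c-e.
\end{equation}
Equality holds for $c=m$. It fails for $c=1$, because $V\cap Z_1=V\cap Z_2$. Let $k$ be the least $c$ for which equality holds, so $2\le k\le m$.

Let $U$ be the intersection of $U_0$ with an $e$-dimensional affine subspace that meets $W$ transversally at $y$. The slice $M_m\times U$ is cut out of $M_m\times U_0$ by $\dim W$ equations. Hence its intersection with $V\cap Z_k$ has dimension at least $\dim Z_k(m)$ at $y$. Thus $V\cap(M_m\times U)$ satisfies the hypotheses of Lemma~\ref{lem:key}, and we get
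\begin{equation}\label{eq:step}
t\ge2(m-k)+3.
\end{equation}
In particular $t\ge3$ and $m-(k-1)\le\floor{(t-1)/2}$.

Now let $W'$ be an irreducible component of $V\cap Z_{k-1}$ through $y$, and let $e'$ be its codimension in $Z_{k-1}$. The minimality of $k$ gives $e'\ge e+1$, and Krull's height theorem gives $e'\le s$. There are two cases.

Suppose first that $W'$ meets $S_{k-1}$. Then $k-1\ge2$, as $V\cap S_1=\emptyset$, and $W'\cap S_{k-1}$ is a component of $V\cap S_{k-1}$ of codimension $e'$. By induction, $s-e'\ge3$ and $k-1\le\mu(s-e')\le\mu(t-1)$. So by~\eqref{eq:mu},
\[
m\le\mu(t-1)+\floor{(t-1)/2}=\mu(t).
\]

Otherwise $W'\sub Z_k$. Then~\eqref{eq:dim} gives $\dim W'\le\dim Z_k-e$. As $Z_k$ has codimension $2k-1$ in $Z_{k-1}$, we get $s\ge e'\ge e+2k-1$, that is, $t\ge2k-1$. Adding this to~\eqref{eq:step} yields $m\le t-1\le\mu(t)$. This completes the induction.
\end{proof}

\begin{remark}\label{rem:limit}
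The square root arises because one step of the induction may lower the corank by about $s/2$ while raising the codimension by only $1$. We do not know whether this can actually happen. If the hypotheses of Proposition~\ref{prop:zeros} imply $n=O(s)$, then $\str(\det_n)=\Theta(n)$.
\end{remark}

\end{document}
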